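\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmn}{Theorem}
\newtheorem*{defnn}{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\wh}{\widehat}
\newcommand{\Qp}{\overline{\Q}_p}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}

\title{Stable Forms and the $p$-adic Jacquet--Langlands Correspondence}
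\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that stable automorphic forms are dense in the $p$-adic Hecke algebra of a semisimple group with discrete series, acting on completed homology modulo torsion. We deduce that this algebra is unchanged by inner twisting at $p$ and at infinity.
\end{abstract}
\maketitle

\section{Introduction}

Our aim is to prove a $p$-adic Jacquet--Langlands correspondence for semisimple groups of arbitrary type. A classical automorphic representation can fail to transfer to an inner form, either because one of its local components does not transfer or because a multiplicity formula forbids it. For inner forms that differ only at $p$ and $\infty$, both obstructions are expected to disappear $p$-adically, since the big Hecke algebra should be a Galois deformation ring with no condition at $p$ (see \cite{Em}). We prove that they do for all semisimple groups that are compact at infinity. For all other semisimple groups with discrete series we prove the same modulo torsion over the Iwasawa algebra.

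The setting is as follows. Let $G$ be a connected semisimple group over $\Q$ such that $G(\R)$ has a compact maximal torus, and let $2q$ be the dimension of its symmetric space. Let $S$ be a finite set of primes containing $p$, and let $K^p=\prod_{l\neq p}K_l$ be a tame level that is hyperspecial outside $S$. We write $\cH$ for the spherical Hecke algebra away from $S$, with $p$-adic integral coefficients, and $\wh\cH$ for its profinite completion. The ring $\wh\cH$ acts on the completed homology $\widetilde H_q$ of tame level $K^p$. This is a finitely generated module over the Iwasawa algebra $\Lambda$ of a small compact open subgroup of $G(\Q_p)$.

\begin{defnn}[Definition \ref{def:T}]
For $t\in\wh\cH$ let $r_G(t)$ be the $\Lambda$-rank of $t\widetilde H_q$. The \emph{big Hecke algebra} $\T(G,K^p)$ is the quotient of $\wh\cH$ by the ideal of all $t$ with $r_G(t)=0$.
\end{defnn}

If $G(\R)$ is compact, then $\widetilde H_0$ is free and $\T(G,K^p)$ is the usual Hecke algebra of all $p$-adic automorphic forms of tame level $K^p$.

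Let $G'$ be an inner form of $G$, with a tame level $K'^p$ that is hyperspecial outside $S$. The two spherical Hecke algebras are canonically identified. We say that $K'^p$ \emph{receives} $K^p$ if, for each $l\in S\setminus\{p\}$, some $K'_l$-bi-invariant function has the same stable orbital integrals as $\mathbf 1_{K_l}$. The two levels \emph{match} if this function can always be taken to be a multiple of $\mathbf 1_{K'_l}$. For instance, levels match if they correspond under an isomorphism $G(\A_f^p)\cong G'(\A_f^p)$ in the class of the inner twist. If $G'$ is quasi-split, every level that is small enough at $S\setminus\{p\}$ receives $K^p$.

\begin{thmn}[Theorems \ref{thm:dense} and \ref{thm:main}]\leavevmode
\begin{enumerate}
\item No non-zero element of $\cH$ is a zero divisor in $\T(G,K^p)$. An element of $\wh\cH$ that vanishes at all stable eigensystems (Definition \ref{def:stable}) is zero in $\T(G,K^p)$.
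\item If $K'^p$ receives $K^p$, the identity of $\wh\cH$ induces a surjection $\T(G',K'^p)\to\T(G,K^p)$.
\item If the levels match, this map is an isomorphism, and
\[
r_G(t)/r_G(1)=r_{G'}(t)/r_{G'}(1)\quad\text{for all }t\in\wh\cH.
\]
\end{enumerate}
\end{thmn}

In particular, every automorphic form on a group that is compact at infinity can be approximated $p$-adically by cusp forms on the quasi-split inner form (Corollary \ref{cor:cong}). This includes groups of type $E_8$, for which there is neither a Shimura variety nor a base change to $\mathrm{GL}_n$. If $G(\R)$ is not compact, we prove nothing about the $\Lambda$-torsion in completed homology; see Remark \ref{rem:scope}.

The model for such results is Serre's comparison of modular forms and quaternionic forms modulo $p$ \cite{Se}. It was extended to Siegel modular forms by Ghitza \cite{Gh} and to Shimura varieties of Hodge type by Terakado and Yu \cite{TY}. Big Hecke algebras of inner forms of $\mathrm{GL}_2$ were compared by Emerton \cite{Em}, Scholze \cite{Sch} and Howe \cite{Ho}. Emerton and Pa\v{s}k\=unas \cite{EP} and Fintzen and Shin \cite{FS} proved that, on groups compact at infinity, forms which are supercuspidal at $p$ are dense. From \cite{Sch}, \cite{EP} and \cite{FS} we take the use of cuspidal characters that are trivial modulo $p$.

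Supercuspidal forms can still be endoscopic, so their density does not give a transfer. One needs the density of stable forms. For eigenvarieties of inner forms of $\mathrm{SL}_2$, the technique of reaching endoscopic points through a dense set of stable points is due to Ludwig \cite{Lu}. To obtain such a set in general we divide the endoscopic data into two classes, according to an invariant in the cohomology of the centre of $\wh G_{\mathrm{sc}}$. The first class is killed by characters at $p$ attached to Coxeter tori, which play the role that Euler--Poincar\'e functions play in \cite{K2}. The second class is killed by a single non-zero Hecke operator. A limit multiplicity argument shows that this operator is not a zero divisor, so nothing is lost by inverting it. Only the elliptic part of the trace formula has to be stabilized, and the weighted fundamental lemma is not used.

\medskip
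\textbf{Notation.} We fix an isomorphism $\Qp\cong\C$ and suppress it. Let $E\subset\Qp$ be a finite extension of $\Q_p$, with integers $\cO$, uniformizer $\varpi$ and residue field $k$. Then $\cH=\cO[K^S\backslash G(\A_f^S)/K^S]$, and $\cH_\C=\cH\otimes_\cO\C$ is a domain by the Satake isomorphism. We give $K^p$ volume one and fix a maximal compact subgroup $K_\infty\subset G(\R)$. An \emph{eigensystem} is an $\cO$-algebra homomorphism from $\cH$ to the integers of a finite extension of $E$ in $\Qp$. It extends continuously to $\wh\cH$.

The absolute Galois groups of $\Q$ and $\Q_p$ are $\Gamma$ and $\Gamma_p$. We write $G^*$ for the quasi-split inner form of $G$, $W$ for the Weyl group, $\wh G_{\mathrm{sc}}$ for the dual group of $G_{\mathrm{ad}}$, and $Z$ for the centre of $\wh G_{\mathrm{sc}}$. Functions on two inner forms \emph{have the same stable orbital integrals} if they have a common transfer to $G^*$.

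\section{Completed homology and ranks of Hecke operators}

Let $d=\dim G$ and let $\g$ be the Lie algebra of $G(\Q_p)$. Choose a lattice $L\subset\g$ with $[L,L]\subset p^2L$, so small that $\exp$ maps it bijectively onto an open subgroup $U_0$ of $G(\Q_p)$. Then $U_0$ is a uniform pro-$p$ group, $U_m=\exp(p^mL)$ is a normal subgroup of index $p^{md}$, and
\begin{equation}\label{eq:bch}
\log(\exp Y\exp Y')\equiv Y+Y' \pmod{p^{2m}L}\qquad (Y,Y'\in p^mL).
\end{equation}
The ring $\Lambda=\cO[[U_0]]$ is a noetherian domain. If $g_1,\dots,g_d$ generate $U_0$, the graded ring of $k[[U_0]]$ for the augmentation filtration is $k[z_1,\dots,z_d]$, where $z_i$ is the symbol of $g_i-1$. For these facts see \cite{DDMS}. Let $D$ be the skew field of fractions of $\Lambda$.

Put
\[
\cX_m=G(\Q)\backslash G(\A)/K_\infty K^pU_m,\qquad \widetilde H_i=\varprojlim_m H_i(\cX_m,\cO).
\]
Since $U_0$ is torsion-free, the $\cX_m$ form a tower of coverings of manifolds. We let $\cH$ act on homology by the transpose of its action on cohomology.

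A triangulation of the Borel--Serre compactification of $\cX_0$ gives a bounded complex $P$ of finite free $\Lambda$-modules with homology $\widetilde H_*$, on which $\cH$ acts up to homotopy (see \cite[\S2]{GN}). For a finite-dimensional continuous representation $M$ of $U_m$, the complex $\Hom_\Lambda(P,\Ind_{U_m}^{U_0}M)$ computes $H^*(\cX_m,M)$ with its Hecke action. The ring of endomorphisms of $P$ up to homotopy is profinite, so every element of $\wh\cH$ is represented by a chain map.

\begin{defn}\label{def:T}
For $t\in\wh\cH$ let $r_G(t)$ be the rank of $t$ on the $D$-vector space $D\otimes_\Lambda\widetilde H_q$. We define $\T(G,K^p)$ to be the image of $\wh\cH$ in the endomorphism ring of this space.
\end{defn}

Neither $\T(G,K^p)$ nor the ratios of the numbers $r_G(t)$ depend on $L$. The next result is a twisted form of a theorem of Harris \cite{Har}; see also \cite{BLLS}.

\begin{prop}\label{prop:approx}
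Let $V$ be an algebraic representation of $G$ over $\Qp$. For each large $m$ let $\chi_m$ be a character of $U_m$ of finite order. Then for all $t\in\wh\cH$,
\[
\lim_{m\to\infty}p^{-md}\rk\bigl(t\mid H^q(\cX_m,V\otimes\chi_m)\bigr)=r_G(t)\dim V.
\]
\end{prop}

\begin{proof}
Let $I_m=\Ind_{U_m}^{U_0}(V\otimes\chi_m)$. For a matrix $A$ over $\Lambda$, let $\rho_m(A)$ be the rank of the map it defines between powers of $I_m$, divided by $\dim I_m$. We claim that $\rho_m(A)$ tends to the rank of $A$ over $D$.

First let $A=a$ be a non-zero element of $\Lambda$. We may assume that $a\notin\varpi\Lambda$. The character $\chi_m$ has $p$-power order, and for large $m$ the group $U_m$ acts trivially on the reduction of a fixed lattice in $V$. So $I_m$ has a lattice whose reduction is a sum of copies of the regular representation of $U_0/U_m$. It suffices to bound from below the rank of $a$ on $k[U_0/U_m]$.

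The graded ring of $k[U_0/U_m]$ is a quotient of $k[z_1,\dots,z_d]/(z_1^{p^m},\dots,z_d^{p^m})$, and is equal to it by counting dimensions. Let $\delta$ be the degree of the symbol of $a$ modulo $\varpi$. Multiplication by this symbol is injective on the span of the monomials with all exponents less than $p^m-\delta$. Hence $\rho_m(a)\geq(1-\delta p^{-m})^d$ for large $m$, and $\rho_m(a)\to1$.

Next let $B$ be an $n\times n$ matrix over $\Lambda$ that is invertible over $D$. Clearing denominators, we find a matrix $B'$ over $\Lambda$ such that $B'B$ is a non-zero scalar matrix. So $\rho_m(B)\to n$. For a general $A$ there are two such square matrices $B$ and $C$ for which $BAC$ is diagonal. The claim follows.

Finally, let $C^{q-1}\xrightarrow{a}C^q\xrightarrow{b}C^{q+1}$ be part of a complex of finite-dimensional vector spaces, and let $t$ be a chain map. Its rank on $H^q$ is
\[
\rk\begin{pmatrix}a&t\\0&b\end{pmatrix}-\rk a-\rk b.
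\]
Apply this to $\Hom_\Lambda(P,I_m)$ and to $\Hom_\Lambda(P,D)$, and use the claim.
\end{proof}

The proposition shows that $r_G(t)$ does not change when $E$ is enlarged. We will enlarge $E$ without further comment.

\section{Characters of Coxeter type}

We construct characters of the groups $U_m$ and determine their endoscopic transfers. For a maximal torus $T$ of $G_{\Q_p}$, let $\wh T_{\mathrm{sc}}\supset Z$ be the dual of its image $T_{\mathrm{ad}}$ in the adjoint group.

\begin{defn}
The torus $T$ is \emph{of Coxeter type} if $\wh T_{\mathrm{sc}}^{\Gamma_p}\subset Z$. Equivalently, every coroot maps to zero in the coinvariants $X_*(T_{\mathrm{ad}})_{\Gamma_p}$.
\end{defn}

Such a torus is anisotropic, because these coinvariants are finite.

\begin{lem}\label{lem:torus}
The group $G_{\Q_p}$ has a maximal torus of Coxeter type.
\end{lem}

\begin{proof}
Elliptic maximal tori transfer to all inner forms \cite[\S10]{K1}, and the condition is compatible with isogenies, products and restriction of scalars. So it suffices to treat a quasi-split absolutely simple adjoint group over a finite extension $F$ of $\Q_p$. For such a group every Galois cocycle with values in $W$ comes from a maximal torus \cite{R}. Let $I$ be the inertia group of $F$ and $\sigma$ a Frobenius element. They act on the coweight lattice $P^\vee$ by permuting the fundamental coweights.

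Suppose first that each $I$-orbit $O$ of simple roots consists of mutually orthogonal roots. The coinvariants $M=(P^\vee)_I$ are free on the images $e_O$ of the fundamental coweights. Let $a_O\in M$ be the common image of the coroots $\alpha^\vee$ for $\alpha\in O$. Put $s_O=\prod_{\alpha\in O}s_\alpha\in W^I$. Then $s_Oe_O=e_O-a_O$, and $s_O$ fixes the other basis vectors.

Choose representatives $O_1,\dots,O_n$ for the action of $\sigma$ on the set of $I$-orbits, and put $c=s_{O_1}\cdots s_{O_n}$. Let $T$ be attached to the cocycle that is trivial on $I$ and sends $\sigma$ to $c$. The Galois coinvariants of $X_*(T)$ are $M/(c\sigma-1)M$. In this quotient $cy\equiv\sigma^{-1}y$ for all $y\in M$.

If $O$ is not one of the $O_i$, then $ce_O=e_O$, so $e_O\equiv e_{\sigma^{-1}O}$. Thus the basis vectors in each $\sigma$-orbit are congruent to each other. It follows that $\sigma^{-1}y\equiv y$, and hence $cy\equiv y$, for all $y$. Now
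\[
e_{O_i}-ce_{O_i}=s_{O_1}\cdots s_{O_{i-1}}a_{O_i}\in a_{O_i}+\sum_{j<i}\Z a_{O_j}.
\]
By induction every $a_{O_i}$ is congruent to zero. Since $a_{\sigma O}=\sigma a_O\equiv a_O$, so is every $a_O$. Hence $T$ is of Coxeter type.

The only remaining case is that of a group of type $A_{2n}$ which splits over a ramified quadratic extension. Let $\epsilon$ be the corresponding quadratic character, and let $u$ be the unramified homomorphism to $W$ that sends $\sigma$ to a Coxeter element $c$. The automorphism $-1$ lies in the $W$-coset of the diagram automorphism. So there is a maximal torus whose Galois action on $P^\vee$ is $\tau\mapsto\epsilon(\tau)u(\tau)$. As $\epsilon$ is ramified, some $\tau$ acts by $c$. The computation above, for the split group, shows that $(c-1)P^\vee$ contains all coroots.
\end{proof}

Let $\Omega\subset\g$ be the set of regular semisimple elements whose centralizer is of Coxeter type. It is open, non-empty, and stable under scaling and stable conjugacy. Fix a non-trivial character $\psi$ of $\Q_p$ and let $\langle\ ,\ \rangle$ be the Killing form. We take Fourier transforms, and the dual lattice $L^\vee$, with respect to $\psi(\langle\ ,\ \rangle)$.

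Let $\Xi$ be the set of cosets $\xi\in\g/L^\vee$ that are contained in $\Omega$. It is non-empty, since $\Omega$ is open and stable under scaling. For $\xi\in\Xi$ put
\[
\chi_{\xi,m}(\exp Y)=\psi(\langle\xi,p^{-m}Y\rangle)\qquad(Y\in p^mL).
\]
By \eqref{eq:bch} this is a character of $U_m$ as soon as $p^m\xi\subset L^\vee$. We only consider such $m$.

\begin{lem}\label{lem:cusp}
Let $N$ be the unipotent radical of a proper parabolic subgroup of $G_{\Q_p}$. Then $\chi_{\xi,m}$ is non-trivial on $U_m\cap N(\Q_p)$.
\end{lem}

\begin{proof}
Let $\mathfrak n$ be the Lie algebra of $N$. If the character were trivial, then $\xi$ would lie in the annihilator $L^\vee+\mathfrak n^\perp$ of $L\cap\mathfrak n$. So $\xi$ would meet the proper parabolic subalgebra $\mathfrak n^\perp$. But the elements of $\Omega$ are regular and elliptic.
\end{proof}

Let $\varphi\colon\Xi\to\C$ have finite support. We also view $\varphi$ as an element of $C_c^\infty(\Omega)$. Define
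\[
f_{\varphi,m}=\vol(U_m)^{-1}\sum_{\xi}\varphi(\xi)\chi_{\xi,m}\in C_c^\infty(G(\Q_p)),
\]
where the characters are extended by zero. There is a constant $C\neq0$, independent of $m$, such that
\begin{equation}\label{eq:ft}
f_{\varphi,m}(\exp Y)=Cp^{md}\,\wh\varphi(p^{-m}Y)\qquad(Y\in p^mL),
\end{equation}
and the right side vanishes outside $p^mL$. The exponential identifies a stably invariant neighbourhood of $0$ in $\g$ with one of $1$ in $G(\Q_p)$, compatibly with centralizers and stable conjugacy. So, for large $m$, the stable and $\kappa$-orbital integrals of $f_{\varphi,m}$ are those of the function on $\g$ on the right of \eqref{eq:ft}.

We use the following theorem of Waldspurger \cite{W1}, which is unconditional by \cite{W2} and \cite{Ngo}.

\begin{thm}\label{thm:wald}
Let $\mathfrak h$ be the Lie algebra of an endoscopic group of $G_{\Q_p}$, possibly $G^*_{\Q_p}$, with the bilinear form induced by that of $\g$. There is a constant $c\neq0$ with the following property. If $\varphi^H\in C_c^\infty(\mathfrak h)$ is a transfer of $\varphi\in C_c^\infty(\g)$, then $c\,\wh{\varphi^H}$ is a transfer of $\wh\varphi$.
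\end{thm}

Let $H$ be an endoscopic datum for $G$ over $\Q$, with semisimple element $s\in\wh G$. We call it \emph{proper} if $s$ is not central. Identify the maximal torus of a pinning of $\wh H$ with the maximal torus $\wh T$ of a pinning of $\wh G$. An element $\sigma\in\Gamma$ then acts on $\wh T$ in two ways, by $\sigma_G$ and by $\sigma_H\in W\sigma_G$. The image of $s$ in $\wh T_{\mathrm{ad}}$ is fixed by $\sigma_H$. So for a lift $\tilde s\in\wh T_{\mathrm{sc}}$ of $s$,
\[
a(\sigma)=\sigma_H(\tilde s)\,\tilde s^{-1}
\]
is a cocycle with values in $Z$. Its class $a_H\in H^1(\Gamma,Z)$ does not change if $\tilde s$ is multiplied by an element of $Z$.

\begin{lem}\label{lem:local}
\leavevmode
\begin{enumerate}
\item If $H$ is proper and $a_H$ is trivial, then $0$ is a transfer of $f_{\varphi,m}$ to $H$ for all large $m$.
\item Let $G'$ be an inner form of $G$, with corresponding set $\Xi'$. There are a non-zero function $\varphi\geq0$ on $\Xi$ and a function $\varphi'$ on $\Xi'$, both of finite support, such that $f_{\varphi,m}$ and $f_{\varphi',m}$ have the same stable orbital integrals for all large $m$.
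\end{enumerate}
\end{lem}

\begin{proof}
(1) After multiplying $\tilde s$ by an element of $Z$, we may assume that it is fixed by all $\sigma_H$. It is also fixed by the Weyl group $W_H$ of $\wh H$, which is generated by reflections in roots $\alpha$ with $\alpha(\tilde s)=1$. If a maximal torus $T$ of $G_{\Q_p}$ comes from $H$, then each $\sigma\in\Gamma_p$ acts on its dual through an element of $W_H\sigma_H$. So $\tilde s$ is a non-central fixed point, and $T$ is not of Coxeter type.

Hence no element of $\Omega$ comes from $\mathfrak h$, and every function in $C_c^\infty(\Omega)$ has transfer $0$. The right side of \eqref{eq:ft} is the Fourier transform of such a function. By Theorem \ref{thm:wald} it has transfer $0$. This means that its $\kappa$-orbital integrals vanish for all pairs $(T,\kappa)$ coming from $H$. The same is then true of $f_{\varphi,m}$.

(2) Elliptic tori transfer to all inner forms, so the sets $\Omega$ for $G$, $G'$ and $G^*$ have the same image $B$ in the $\Q_p$-points of the common adjoint quotient. Each of them is a submersion onto $B$, and stable orbital integrals are integrals along the fibres. So each element of $C_c^\infty(B)$ is the stable orbital integral of a function on each of the three sets.

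Start with any non-zero $\varphi\geq0$ in $C_c^\infty(\Omega)$, and choose $\varphi'\in C_c^\infty(\Omega')$ with the same stable orbital integrals. This property is preserved by simultaneous dilation. So we may assume that $\varphi$ and $\varphi'$ are invariant under $L^\vee$ and $L'^\vee$. Apply Theorem \ref{thm:wald} to $G$ and to $G'$, with endoscopic group $G^*$. It shows that $\wh\varphi$ has the same stable orbital integrals as a constant multiple of $\wh{\varphi'}$. Now use \eqref{eq:ft} and absorb the constants into $\varphi'$.
\end{proof}

\section{Density of stable forms and existence of the transfer}

Fix an irreducible algebraic representation $V$ of $G$ with regular highest weight. For $\xi\in\Xi$ put
\[
A_m(\xi)=H^q(\cX_m,V\otimes\chi_{\xi,m}).
\]
By Franke's theorem \cite{Fr}, cohomology with coefficients in $V$ is the relative Lie algebra cohomology of the space of all automorphic forms. By Lemma \ref{lem:cusp}, an automorphic form on which $U_m$ acts by $\chi_{\xi,m}^{-1}$ has vanishing constant terms. Hence
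\[
H^*(\cX_m,V\otimes\chi_{\xi,m})=\bigoplus_{\pi}H^*(\operatorname{Lie}G(\R),K_\infty;\pi_\infty\otimes V)\otimes(\pi_f\otimes\chi_{\xi,m})^{K^pU_m},
\]
where $\pi$ runs over the cuspidal spectrum, with multiplicities. Since $V$ is regular, only discrete series $\pi_\infty$ contribute, and only in degree $q$ \cite{VZ}. By Lemma \ref{lem:cusp} again, every $\pi_p$ that contributes is supercuspidal. The algebra $\cH$ acts semisimply on $A_m(\xi)$, and hence so does $\wh\cH$.

Let $f_\infty$ be an Euler--Poincar\'e function for $V$ \cite{CD}. Its stable orbital integral at a strongly regular element $\gamma$ vanishes if $\gamma$ is not elliptic, and is a fixed non-zero multiple of $\tr(\gamma\mid V)$ otherwise. Moreover $f_\infty(1)\neq0$. Both facts are contained in \cite[Theorem 5.1]{A}.

Let $h\in\cH_\C$, and let $u$ be a compactly supported bi-invariant function for $\prod_{l\in S\setminus\{p\}}K_l$. Put $f=f_\infty\otimes f_{\varphi,m}\otimes u\otimes h$. All constant terms of $f_{\varphi,m}$ along proper parabolic subgroups vanish by Lemma \ref{lem:cusp}. So Arthur's Lefschetz formula \cite[Theorem 6.1]{A} reduces to
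\begin{equation}\label{eq:tf}
(-1)^q\sum_\xi\varphi(\xi)\tr\bigl(uh\mid A_m(\xi)\bigr)=T^G_{e}(f).
\end{equation}
Here $T_e^G(f)$ is the elliptic part of the trace formula: the sum of the orbital integrals of $f$ over the elliptic semisimple classes of $G(\Q)$, weighted by the usual volumes.

The following is a limit multiplicity argument; compare \cite{Shi}.

\begin{prop}\label{prop:planch}
We have $r_G(1)>0$, and every non-zero $t\in\cH$ acts bijectively on $D\otimes_\Lambda\widetilde H_q$.
\end{prop}

\begin{proof}
Fix $\xi\in\Xi$ and $h\in\cH_\C$. In \eqref{eq:tf} take $\varphi=\mathbf 1_\xi$ and let $u$ be the unit. The elements $\gamma$ that contribute for some $m$ map into a fixed compact set of adelic points of the adjoint quotient of $G$. They therefore have only finitely many images. As $m\to\infty$, the image of $U_m$ shrinks to that of $1$. So for large $m$ only $\gamma=1$ contributes, and
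\begin{equation}\label{eq:identity}
\tr\bigl(h\mid A_m(\xi)\bigr)=C_0\,p^{md}\,h(1),
\end{equation}
with $C_0\neq0$ independent of $h$ and $m$. Taking $h=1$ and using Proposition \ref{prop:approx}, we get $r_G(1)>0$.

Let $t^*(g)=\overline{t(g^{-1})}$. Cuspidal representations are unitary, so the eigenvalues of $t^*t$ on $A_m(\xi)$ are the numbers $|x(t)|^2$, where $x$ runs over the eigensystems that occur. They lie in $[0,\|t\|_1^2]$. Let $\nu_m$ be the probability measure that counts them with multiplicity.

By \eqref{eq:identity}, the $j$-th moment of $\nu_m$ is equal to $(t^*t)^j(1)$ for large $m$. So $\nu_m$ converges weakly to the image $\nu$ of the spherical Plancherel measure under $|\wh t\,|^2$, where $\wh t$ is the Satake transform. Only finitely many primes are involved in $t$. By Macdonald's formula \cite{Mac}, their Plancherel measure is absolutely continuous with respect to the Haar measure on a compact torus. The function $\wh t$ is a non-zero Laurent polynomial on that torus. Thus $\nu(\{0\})=0$, and so $\nu_m(\{0\})\to0$. Proposition \ref{prop:approx} now gives $r_G(t)=r_G(1)$.
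\end{proof}

We recall what we need from the theory of endoscopy. Local transfers exist by \cite{She}, \cite{W1}, \cite{W2} and \cite{Ngo}. As usual, a transfer to $H$ may be a function on a central extension of $H$, with a fixed central character.

\begin{thm}\label{thm:stab}
\leavevmode
\begin{enumerate}
\item {\rm(\cite{K1}, \cite{LS}, \cite{Lab})} For a factorizable test function $f$ and any choice of transfers $f^H$,
\[
T_e^G(f)=\sum_H\iota(G,H)\,ST_e^H(f^H),
\]
where $H$ runs over the classes of elliptic endoscopic data and the $ST_e^H$ are stable distributions. The only datum that is not proper is $G^*$. We have $\iota(G,G^*)=1$, and $ST_e^{G^*}$ depends only on $G^*$.
\item {\rm(\cite[\S7]{K1}, \cite{Lan})} If $H$ is ramified at a prime $l\notin S$, then every spherical function at $l$ has transfer $0$. Only finitely many classes of elliptic data are unramified outside $S$.
\item {\rm(\cite{Hal}, \cite{W2}, \cite{Ngo})} Fix $H$. For almost all $l$, the homomorphism of spherical Hecke algebras defined by the Satake isomorphism sends every spherical function on $G(\Q_l)$ to a transfer of it.
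\end{enumerate}
\end{thm}

The next lemma deals with the data not covered by Lemma \ref{lem:local}.

\begin{lem}\label{lem:global}
Suppose that $a_H$ is non-trivial. Then there are a prime $l\notin S$ and a non-zero spherical function $t_H$ at $l$ such that every element of the ideal generated by $t_H$ has transfer $0$ to $H$.
\end{lem}

\begin{proof}
We first show that there is a $\sigma\in\Gamma$ with
\begin{equation}\label{eq:sigma}
a(\sigma)\notin\{\sigma(z)z^{-1}: z\in Z\}.
\end{equation}
Suppose not, so that $a_H$ is trivial on every procyclic subgroup. The module $Z$ is a sum of modules induced from the centres $Z_i$ of simple simply connected groups, on which open subgroups $\Gamma_i\subset\Gamma$ act by diagram automorphisms. Under Shapiro's lemma, $a_H$ gives classes in $H^1(\Gamma_i,Z_i)$ that are again trivial on procyclic subgroups. Such a class vanishes on the kernel of the action. So it comes from the image $\Delta$ of $\Gamma_i$ in $\operatorname{Aut}(Z_i)$, and is trivial on the cyclic subgroups of $\Delta$. Either $\Delta$ is cyclic, or it is $S_3$ acting on $(\Z/2)^2$, in which case $H^1(\Delta,Z_i)=0$. Thus $a_H$ is trivial, a contradiction.

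Fix $\sigma$ as in \eqref{eq:sigma} and put $\mathfrak a=X_*(\wh T)\otimes\R$. We claim that
\[
\dim\mathfrak a^{\sigma_H}<\dim\mathfrak a^{\sigma_G}.
\]
If $y\in\mathfrak a^{\sigma_H}$, then $\sigma_G$ preserves the orbit $Wy$, so it fixes the dominant element of that orbit. Hence $\mathfrak a^{\sigma_H}$ lies in the union of the $W$-translates of $\mathfrak a^{\sigma_G}$. So $w\mathfrak a^{\sigma_H}\subset\mathfrak a^{\sigma_G}$ for one $w\in W$.

Suppose that equality holds. Then $w\sigma_Hw^{-1}\sigma_G^{-1}\in W$ fixes $\mathfrak a^{\sigma_G}$ pointwise. This space contains a regular vector, so $w\sigma_Hw^{-1}=\sigma_G$. It follows that $\sigma_G(w\tilde s)=a(\sigma)\,w\tilde s$. The group of $\sigma_G$-fixed points in $\wh T_{\mathrm{ad}}$ is connected, because $\sigma_G$ permutes the simple roots. Its elements therefore lift to $\sigma_G$-fixed points of $\wh T_{\mathrm{sc}}$. So $w\tilde s=zy$ with $z\in Z$ and $\sigma_G(y)=y$. Then $a(\sigma)=\sigma(z)z^{-1}$, contrary to \eqref{eq:sigma}. This proves the claim.

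By Chebotarev's theorem there are infinitely many primes $l$ at which the split rank of $H$ is smaller than that of $G$. Choose one outside $S$ to which Theorem \ref{thm:stab}(3) applies. The two spherical Hecke algebras at $l$ are finitely generated over $\C$, and their Krull dimensions are the split ranks. So the homomorphism between them is not injective. Let $t_H$ be a non-zero element of its kernel.
\end{proof}

Let $t_0$ be the product of the $t_H$ over the finitely many classes of elliptic data that are unramified outside $S$ and have $a_H$ non-trivial. After scaling it and enlarging $E$, we may assume that $t_0$ is a non-zero element of $\cH$. Inner forms have the same endoscopic data, so we may use the same $t_0$ for $G$ and $G'$.

Let $f=f_\infty\otimes f_{\varphi,m}\otimes u\otimes t_0h$ with $h\in\cH_\C$. By Lemma \ref{lem:local}(1), Lemma \ref{lem:global} and Theorem \ref{thm:stab}(2), we may take $f^H=0$ for every proper $H$. Hence, for $m$ larger than a bound independent of $h$,
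\begin{equation}\label{eq:stable}
(-1)^q\sum_\xi\varphi(\xi)\tr\bigl(ut_0h\mid A_m(\xi)\bigr)=ST_e^{G^*}(f^{G^*}).
\end{equation}
This identity is the reason for the following terminology.

\begin{defn}\label{def:stable}
An eigensystem $x$ is \emph{stable} for $(G,K^p)$ if $x(t_0)\neq0$ and $x$ occurs in $A_m(\xi)$, for some $\xi\in\Xi$ and some $m$ such that \eqref{eq:stable} holds for $\varphi=\mathbf 1_\xi$.
\end{defn}

\begin{thm}\label{thm:dense}
No non-zero element of $\cH$ is a zero divisor in $\T(G,K^p)$. If $t\in\wh\cH$ satisfies $x(t)=0$ for all stable $x$, then $t=0$ in $\T(G,K^p)$.
\end{thm}

\begin{proof}
The first assertion follows from Proposition \ref{prop:planch}. For the second, fix $\xi\in\Xi$. The element $tt_0$ annihilates the semisimple module $A_m(\xi)$ for all large $m$. So $r_G(tt_0)=0$ by Proposition \ref{prop:approx}. By Proposition \ref{prop:planch} we have $r_G(t)=r_G(tt_0)$.
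\end{proof}

\begin{thm}\label{thm:main}
Let $G'$ be an inner form of $G$, and let $K'^p$ be a tame level for $G'$ that is hyperspecial outside $S$.
\begin{enumerate}
\item If $K'^p$ receives $K^p$, there is a constant $C$ with $r_G(t)\leq C\,r_{G'}(t)$ for all $t\in\wh\cH$. In particular $\T(G,K^p)$ is a quotient of $\T(G',K'^p)$.
\item If the levels match, then $r_G(t)/r_G(1)=r_{G'}(t)/r_{G'}(1)$ for all $t\in\wh\cH$. In particular $\T(G,K^p)=\T(G',K'^p)$ as quotients of $\wh\cH$.
\end{enumerate}
\end{thm}

\begin{proof}
The group $G'(\R)$ also has a compact maximal torus, so everything above applies to $G'$, with the same $V$. We mark the objects attached to $G'$ with a prime.

Choose $\varphi$ and $\varphi'$ as in Lemma \ref{lem:local}(2). Let $u$ be the unit, and let $u'$ be a bi-invariant function for $\prod_{l\in S\setminus\{p\}}K'_l$ with the same stable orbital integrals. The stable orbital integrals of $f_\infty$ and $f'_\infty$ are proportional. Outside $S$ the two groups, with their hyperspecial subgroups, are isomorphic in the class of the inner twist. So an element of $\cH_\C$ has the same stable orbital integrals on both. Applying \eqref{eq:stable} to $G$ and to $G'$, we obtain
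\[
\sum_\xi\varphi(\xi)\tr\bigl(t_0h\mid A_m(\xi)\bigr)=c\sum_{\xi'}\varphi'(\xi')\tr\bigl(u't_0h\mid A'_m(\xi')\bigr)
\]
for all large $m$ and all $h\in\cH_\C$. The constant $c$ depends on neither $m$ nor $h$.

We use a subscript $x$ for the $x$-eigenspace. By linear independence of characters, every $x$ with $x(t_0)\neq0$ satisfies
\begin{equation}\label{eq:mult}
\sum_\xi\varphi(\xi)\dim A_m(\xi)_x=c\sum_{\xi'}\varphi'(\xi')\tr\bigl(u'\mid A'_m(\xi')_x\bigr).
\end{equation}
Let $t\in\wh\cH$, and sum \eqref{eq:mult} over all $x$ with $x(tt_0)\neq0$. By unitarity, the eigenvalues of $u'$ have absolute value at most $\|u'\|_1$. Hence
\[
\sum_\xi\varphi(\xi)\rk\bigl(tt_0\mid A_m(\xi)\bigr)\leq|c|\,\|u'\|_1\sum_{\xi'}|\varphi'(\xi')|\rk\bigl(tt_0\mid A'_m(\xi')\bigr).
\]
Divide by $p^{md}$ and let $m\to\infty$. Since $\sum\varphi(\xi)>0$, Proposition \ref{prop:approx} gives $r_G(tt_0)\leq C\,r_{G'}(tt_0)$, with $C$ independent of $t$. By Proposition \ref{prop:planch} we may remove $t_0$ on both sides. This proves (1).

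If the levels match, we may take $u'$ to act as a scalar. The sum of \eqref{eq:mult} is then an equality between linear combinations of ranks. In the limit it gives $r_G(t)=c'r_{G'}(t)$, with $c'$ independent of $t$. Taking $t=1$ determines $c'$ and proves (2).
\end{proof}

\section{Consequences}

Suppose that $G(\R)$ is compact. Then $q=0$ and $\widetilde H_0$ is a free $\Lambda$-module. So $\T(G,K^p)$ is the image of $\wh\cH$ in the endomorphisms of $\widetilde H_0$, or equivalently of the space of continuous $\cO$-valued functions on $G(\Q)\backslash G(\A_f)/K^p$. The eigensystem of an automorphic representation with a $K^p$-fixed vector occurs in $\Hom_{U_m}(\widetilde H_0,V_0)$ for some $m$ and some algebraic $V_0$. It therefore factors through $\T(G,K^p)$. In this case the correspondence is complete.

\begin{cor}
Let $G$ and $G'$ be inner forms of each other, both compact at infinity, with matching tame levels. Their Hecke algebras of $p$-adic automorphic forms are isomorphic as $\cH$-algebras.
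\end{cor}

\begin{proof}
This is Theorem \ref{thm:main}(2).
\end{proof}

For other inner forms we obtain congruences to classical cusp forms.

\begin{cor}\label{cor:cong}
Suppose that $G(\R)$ is compact, and let $x_0\colon\cH\to\cO$ be the eigensystem of an automorphic representation of $G$ with a $K^p$-fixed vector. Let $G'$ be an inner form with a level $K'^p$ that receives $K^p$, and let $V$ be of regular highest weight. For every $n\geq1$ there are cuspidal automorphic representations $\pi_1,\dots,\pi_j$ of $G'$, with eigensystems $x_1,\dots,x_j$, such that:
\begin{enumerate}
\item each $\pi_i$ has a $K'^p$-fixed vector, is supercuspidal at $p$, and is at infinity a discrete series with cohomology for $V$;
\item every $h\in\cH$ with $x_1(h)=\dots=x_j(h)=0$ satisfies $x_0(h)\equiv0\pmod{p^n}$.
\end{enumerate}
In particular, some $x_i$ defines the same maximal ideal of $\cH$ as $x_0$.
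\end{cor}

\begin{proof}
Consider the closed ideals $\ker x\subset\wh\cH$, where $x$ is stable for $(G',K'^p)$. By Theorem \ref{thm:dense} for $G'$ and Theorem \ref{thm:main}(1), their intersection lies in $\ker x_0$. It therefore lies in the open ideal $x_0^{-1}(p^n\cO)$. As $\wh\cH$ is compact, so does the intersection of finitely many of them. This gives (2), and (1) holds for every stable eigensystem.

The maximal ideal $x_0^{-1}(\varpi\cO)$ of $\cH$ contains the intersection of the $\ker x_i$, so it contains one of them. The last assertion follows, because $x_i(\cH)$ is a local ring.
\end{proof}

\begin{rem}
There are groups over $\Q$ of types $G_2$, $F_4$ and $E_8$ that are compact at infinity and split at every prime \cite{Gr}. Let $G$ be one of them, let $G'$ be the split form, and take $S=\{p\}$. The levels match, so the corollary gives cusp forms on $G'$ that are unramified outside $p$. It applies even to the trivial representation of $G$, whose eigensystem is not that of any cusp form on $G'$, by strong approximation.
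\end{rem}

Bella\"iche showed that the operators $T_l$ on modular forms of level one modulo $2$ are algebraically independent (see \cite[\S7]{NS}). In characteristic zero the analogous statement holds on each irreducible component, for every $G$ with discrete series.

\begin{cor}
The map $\cH\to\T(G,K^p)/\mathfrak p$ is injective for every minimal prime $\mathfrak p$.
\end{cor}

\begin{proof}
A minimal prime consists of zero divisors, so this follows from Theorem \ref{thm:dense}.
\end{proof}

\begin{rem}\label{rem:scope}
Suppose that $G(\R)$ is not compact. We have not shown that every cuspidal eigensystem of $G$ factors through $\T(G,K^p)$. So we do not obtain the converse of Corollary \ref{cor:cong} for an individual cusp form. If $G$ is anisotropic over $\Q$, the codimension bounds conjectured by Calegari and Emerton \cite{CE} would imply, by Poincar\'e duality, that $\widetilde H_q$ has no $\Lambda$-torsion. Theorem \ref{thm:main} would then apply to the full Hecke algebra of $\widetilde H_q$.
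\end{rem}

\end{document}
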